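# Quantum variance for arithmetic quotients of products of hyperbolic planes and hyperbolic 3-spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the quantum variance of Hecke–Maass forms on the quotient of $(\mathbb H^2)^a\times(\mathbb H^3)^b$, $a\ge1$, attached to a maximal order in any quaternion algebra over a number field of odd narrow class number. Hilbert modular varieties are included. The variance carries no arithmetic weights and is taken over an arbitrary dilated region of spectral parameters. It equals the classical variance of the Weyl chamber flow multiplied by a central $L$-value and an explicit Euler product. The factors $\mathbb H^3$ are treated by a sharp bound for Fourier coefficients of metaplectic cusp forms in narrow sectors.

## 1. Introduction

The fluctuations of the masses of Hecke eigenforms are governed by central values of $L$-functions. For large Laplace eigenvalue, the asymptotic formulae for their variance in the literature known to us concern hyperbolic surfaces. This article treats the spaces of higher rank attached to quaternion algebras. For quantum unique ergodicity on these spaces, see [SS].

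Let $B$ be a quaternion algebra, possibly split, over a number field $F$, and let $\mathcal O\subset B$ be a maximal order. Let $S$ be the set of finite places where $B$ ramifies, and $\mathcal V$ the set of archimedean places where it splits. Suppose that $\mathcal V$ has $a$ real and $b$ complex places, and put $r=a+b$ and $d_v=[F_v:\mathbb R]$.

**Hypothesis (H).**
- The narrow class number of $F$ is odd.
- $a\ge1$.

Give $X=\mathcal O^1\backslash\big((\mathbb H^2)^a\times(\mathbb H^3)^b\big)$ its invariant probability measure. Let $\{\phi_j\}$ be an orthonormal basis of Hecke–Maass cusp forms on $X$; in the compact case, cuspidal means orthogonal to the constants. Write the Laplace eigenvalue of $\phi_j$ at $v\in\mathcal V$ as $d_v^2/4+t_{j,v}^2$, and put $|t_j|=(|t_{j,v}|)_v\in[0,\infty)^r$. We study the periods
$$\mu_j(\psi)=\int_X\psi\,|\phi_j|^2,$$
where $\psi$ is a fixed member of the basis. They vanish unless $\psi$ is *even*, that is, invariant under the normalizer of $\mathcal O$ in $B^\times$.

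An even $\psi$ generates a cuspidal representation of $PB^\times(\mathbb A)$. Let $\lambda_\psi(\mathfrak p)$ be its normalized Hecke eigenvalues, and $L^S(s,\psi)$ its finite $L$-function without the factors at $S$. With $q=\mathbf N\mathfrak p$, put
$$C(\psi)=\prod_{\mathfrak p\notin S}\Big(1-\frac{\lambda_\psi(\mathfrak p)}{q^{1/2}(q+1)}\Big),\qquad V(\psi)=\prod_{v\in\mathcal V}\int_{\mathbb R}\Xi_v(t_{\psi,v},\ell)\,d\ell ,$$
where $\Xi_v(t,\ell)$ is the spherical function at distance $\ell$. Both numbers are positive. The second is the integral of the autocorrelation of $\psi$ along the Weyl chamber flow.

**Theorem 1.1** (Theorem 7.2). *Under Hypothesis (H), let $\psi,\psi'$ be even members of the basis. Let $\Omega\subset[0,\infty)^r$ be bounded, with boundary of measure zero. Then*
$$\lim_{T\to\infty}\frac1{T^r}\sum_{|t_j|\in T\Omega}\mu_j(\psi)\overline{\mu_j(\psi')}=\delta_{\psi,\psi'}\,\frac{2^{|S|}}{\pi^r}\,\mathrm{vol}(\Omega)\,C(\psi)\,L^S(\tfrac12,\psi)\,V(\psi).$$

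For the modular surface, the variance was found by Luo and Sarnak [LS] for holomorphic forms, and by Zhao [Z] and Sarnak and Zhao [SZ] for Maass forms. Nelson [N2, Theorem 1] treated compact surfaces, that is, $(a,b)=(1,0)$ with $B$ a division algebra. He makes the same class number assumption and inserts the weights $L^S(1,\mathrm{Ad}\,\phi_j)$. For $r=1$, our constant is the one he indicates for the unweighted sum. Theorem 1.1 extends these results, for observables on $X$, to every rank and to fields with complex places.

Here are two cases with $B=M_2(F)$ and $\Omega$ a quarter disc.

**Example 1.** Let $F=\mathbb Q(\sqrt5)$, so that $X$ is a Hilbert modular surface. The sum of $|\mu_j(\psi)|^2$ over the forms of Laplace eigenvalue at most $T^2$ is
$$\frac{T^2}{4\pi}\,C(\psi)L(\tfrac12,\psi)V(\psi)+o(T^2).$$

**Example 2.** Let $F$ be the cubic field of discriminant $-23$. The same formula holds on the five-dimensional space $X=\mathrm{SL}_2(\mathcal O_F)\backslash(\mathbb H^2\times\mathbb H^3)$.

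The theorem gives non-vanishing for $L$-functions of $\mathrm{GL}_3\times\mathrm{GL}_2$.

**Corollary 1.2** (Corollary 7.3). *Under Hypothesis (H), suppose that $\psi$ is even, $L(\frac12,\psi)\ne0$ and $\mathrm{vol}(\Omega)>0$. Then $L(\frac12,\mathrm{Ad}\,\phi_j\times\psi)\neq0$ for $\gg T^r$ forms with $|t_j|\in T\Omega$.*

**Remark 1.**
1. The variance has order $T^r$, whereas the prediction for an ergodic geodesic flow is $T$.
2. The case $a=0$, which contains hyperbolic 3-manifolds, is not settled here. There our error term has the size of the main term.
3. We consider observables on $X$ only, and not microlocal lifts.

Our starting point is Nelson's method [N1, N2, N3]. It writes the variance as a sum of inner products $\langle\theta h,\theta'h'\rangle$, where $\theta,\theta'$ are elementary theta functions and $h,h'$ are Shintani lifts. It then extracts the main term with the Rallis inner product formula. The underlying seesaw, which also occurs in [I1] and [Q], is
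$$\begin{array}{ccc}\mathrm{SO}(B)&&\widetilde{\mathrm{SL}}_2\times\widetilde{\mathrm{SL}}_2\\ |&\times&|\\ \mathrm{SO}(B_0)\times\mathrm{SO}(1)&&\mathrm{SL}_2 .\end{array}$$

In Nelson's setting $\theta$ is essentially fixed and $h$ is a large translate, so the error is small by mixing. This fails at a complex place. Spherical representations form a line in the two-dimensional tempered dual of $\mathrm{SL}_2(\mathbb C)$, and isolating them makes $\theta$ and $h$ oscillate together.

The new ingredient is Lemma 8.3, which shows that this oscillation costs only a bounded factor, for any number of complex places. A saving at one real place then suffices. Its proof combines Landau's positivity argument with a self-improving inequality, in the manner of [HB].

We select the spectrum by analytic continuation of the spherical vector. This device is due to Sarnak [Sa] and to Bernstein and Reznikov [BR], whose dyadic decomposition we also use. The weights are removed by a zero density estimate, as in [SZ].

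Sections 2–4 contain notation and the results we quote. In §5 we evaluate one inner product in two ways. The local integrals are computed in §6, and the main results follow in §7. The estimate of the error term is postponed to §8.

## 2. Notation and conventions

### 2.1. Notation

Let $Q$ be the reduced norm, $B^1$ its kernel, $B_0$ the trace zero subspace of $B$, and $G=PB^\times$. Write $[H]=H(F)\backslash H(\mathbb A)$.

Let $e$ be the standard character of $F\backslash\mathbb A$, so that $e_v(x)=\exp(2\pi i\,\mathrm{tr}_{F_v/\mathbb R}\,x)$ for $v\mid\infty$. At such places $|\cdot|$ is the usual absolute value and $|\cdot|_v=|\cdot|^{d_v}$. For $y\in F_\infty^\times$, put $\mathbf Ny=\prod_v|y_v|_v$. We write
$$\mathbf n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \mathbf t(y)=\begin{pmatrix}y&0\\0&y^{-1}\end{pmatrix}.$$

Implied constants may depend on $F,\mathcal O,\psi,\psi'$. The letters $A$ and $\delta$ denote a large and a small positive constant, and $\mathcal S$ denotes a continuous seminorm. All three may change from line to line.

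### 2.2. Measures

Additive groups carry self-dual measures. The measures $dz/|Q(z)|_v^2$ on $B_v^\times$ and $dy/|y|_v$ on $F_v^\times$ induce measures on $B^1_v$ and $G_v$, whose products are the Tamagawa measures. They compare as follows.

- For finite $\mathfrak p$, the image of $\mathcal O_{\mathfrak p}^\times$ in $G_{\mathfrak p}$ has the same volume as $\mathcal O^1_{\mathfrak p}$.
- For ramified real $v$, we have $\mathrm{vol}(G_v)=\mathrm{vol}(B^1_v)$.
- For $v\in\mathcal V$ and spherical $f$, we have $\int_{G_v}f=2\int_{B^1_v}f$.

Integrals over adelic quotients are taken with probability measures. The symbol $\prod^*_v$ denotes an Euler product in which almost all factors are replaced by the value of the corresponding partial $L$-function.

### 2.3. Special functions

For $v\in\mathcal V$, the spherical function $\Xi_v(t,\ell)$ is $P_{-1/2+it}(\cosh\ell)$ if $v$ is real, and $\sin(t\ell)/(t\sinh\ell)$ if $v$ is complex. Its integral over $\mathbb R$ is, respectively,
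$$\prod_\pm\frac{\Gamma(\frac14\pm\frac{it}2)}{\Gamma(\frac34\pm\frac{it}2)}\qquad\text{and}\qquad\frac\pi t\tanh\frac{\pi t}2 .$$

For $0\le k<1$, put $\kappa=(1-k^2)^{-1/2}$ and $\vartheta=2\arccos k$. Define
$$H_v(t,\kappa)=\begin{cases}\dfrac{2P_{-1/2+it}(-\cos\vartheta)}{\cosh\pi t}&v\text{ real},\\[3mm] \dfrac{2\sinh t(\pi-\vartheta)}{k\sinh\pi t}&v\text{ complex},\end{cases}\qquad \eta_v(x)=\begin{cases}\frac4\pi K_0(2x)&v\text{ real},\\ 2e^{-2x}&v\text{ complex}.\end{cases}$$
Each $\eta_v$ has integral $1$ over $(0,\infty)$, and its Mellin transform has no zeros.

**Lemma 2.1.** *Let $\kappa\ge2$, and let $t$ be real, or imaginary with $|t|\le d_v/4$. Then*
$$0<H_v(t,\kappa)\ll e^{-|t|/\kappa}\log\Big(2+\frac{\kappa}{1+|t|}\Big),$$
*and $H_v(t,\kappa)\gg1$ if $|t|\le\kappa$. As $\kappa\to\infty$, $H_v(\kappa x,\kappa)\to\eta_v(x)$ locally uniformly for $x>0$.*

*Proof.* We have $2/\kappa\le\vartheta\le\pi/3$ and $\kappa\vartheta\to2$, which settles the complex case. In the real case, the Mehler–Dirichlet formula gives
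$$H_v(t,\kappa)=\frac4\pi\int_\vartheta^\pi\frac{\cosh t(\pi-\omega)}{\cosh\pi t}\,\frac{d\omega}{\sqrt{2\cos\vartheta-2\cos\omega}} .$$
Here $2\cos\vartheta-2\cos\omega\asymp\omega^2-\vartheta^2$, and the ratio tends to $1$ as $\omega\to0$. The assertions follow by comparison with $K_0(t\vartheta)=\int_\vartheta^\infty e^{-t\omega}(\omega^2-\vartheta^2)^{-1/2}d\omega$ for $t\geq1$. For $|t|\le1$ the integral is $\asymp\log\kappa$. ∎

## 3. Automorphic forms and $L$-functions

### 3.1. Automorphic forms on $B^1(\mathbb A)$

Let $K^1\subset B^1(\mathbb A)$ be the product of the groups $\mathcal O^1_{\mathfrak p}$ and the standard maximal compact subgroups at infinity. Define $K^*\subset G(\mathbb A)$ in the same way, using the normalizers of the $\mathcal O_{\mathfrak p}$.

By strong approximation, $X=[B^1]/K^1$. Since the narrow class number is odd, $[G]/K^*$ is the quotient of $X$ by the normalizer of $\mathcal O$. Thus even functions on $X$ are the same as $K^*$-invariant functions on $[G]$, and their integrals agree.

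For $\mathfrak p\notin S$, let $T_{\mathfrak p}$ be the Hecke operator of the double coset of $\mathbf t(\varpi_{\mathfrak p})$. Write its eigenvalue on $\phi_j$ as $q\lambda_j(\mathfrak p^2)-1$. For squarefree $\mathfrak n$ prime to $S$, define $\lambda_j(\mathfrak n^2)$ multiplicatively.

**Lemma 3.1.** *Each $\phi_j$ is the restriction of a vector in a unitary cuspidal representation $\pi_j$ of $B^\times(\mathbb A)$. The $\pi_j$ are not dihedral, and the lifts $\mathrm{Ad}\,\pi_j$ are cuspidal and pairwise distinct. The normalizer of $\mathcal O$ acts on $\phi_j$ by a character, so $|\phi_j|^2$ is even.*

*Proof.* The cusp forms on $X$ are spanned by restrictions of $K^1$-fixed vectors in cuspidal representations $\pi$ of $B^\times(\mathbb A)$ [LL]. Such a $\pi$ is a twist of a spherical representation at each split place, and is one-dimensional at each ramified place. Its $K^1$-fixed vectors therefore form a line, which is stable under the inverse image of $K^*$.

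Twisting does not change the restriction of this line to $B^1(\mathbb A)$. Two representations with the same adjoint lift are twists of each other [R, Theorem 4.1.2].

If $\pi\cong\pi\otimes\chi$, then $\chi^2=1$ and $\chi$ is unramified at every finite place, so $\chi=1$. Hence $\mathrm{Ad}\,\pi$ is cuspidal [GJ]. ∎

By [GJ], we also have $|\mathrm{Im}\,t_{j,v}|\le d_v/4$ and $|\lambda_\psi(\mathfrak p)|\le2q^{1/4}$.

### 3.2. $L$-functions

For $\mathfrak p\notin S$,
$$L_{\mathfrak p}(s,\mathrm{Ad}\,\pi_j)^{-1}=1-\lambda_j(\mathfrak p^2)(q^{-s}-q^{-2s})-q^{-3s}.\tag{3.1}$$
Put $\|t_j\|=\max_v|t_{j,v}|$. There are $O(T^A)$ forms with $\|t_j\|\le T$, and their adjoint lifts have analytic conductor $O(T^A)$. We quote three estimates.

- **(L1)** $0<L^S(1,\mathrm{Ad}\,\pi_j)\ll_\epsilon(1+\|t_j\|)^\epsilon$. See [Li] and [HT, §2].
- **(L2)** There is $\sigma_0>0$ such that, for all but $O(T^{1/8})$ of the $j$ with $\|t_j\|\le T^3$, the function $L(s,\mathrm{Ad}\,\pi_j)$ has no zero with $\mathrm{Re}\,s\ge1-2\sigma_0$ and $|\mathrm{Im}\,s|\le T$. This follows from [HT, Theorem 1.1] and Lemma 3.1.
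- **(L3)** For unitary Hecke characters $\chi$ of analytic conductor $\mathfrak c(\chi)$, we have $L(\frac12,\psi\otimes\chi)\ll\mathfrak c(\chi)^{1/2-\delta}$ by [MV], and classically $|L(1,\chi)|^{-1}\ll_\epsilon\mathfrak c(\chi)^\epsilon$.

### 3.3. Representations of $\widetilde{\mathrm{SL}}_2(F_v)$

For $v\mid\infty$, let $\tilde\sigma_v$ be the local Shintani lift of $\psi$ [W], and $u^0$ the distinguished vector specified below. For $y\in F_v^\times$, a Whittaker functional for the character $e_v(y\,\cdot)$ is unique up to scalars. We normalize it as $u\mapsto W_u(y)$ so that
$$W_{\mathbf n(x)u}(y)=e_v(xy)W_u(y),\qquad W_{\mathbf t(\tau)u}(y)=W_u(\tau^2y).$$
Here $\tau>0$ if $v$ is real.

**Ramified real places.** The vector $u^0$ is holomorphic of weight $3/2$. We have $W_{u^0}(y)=y^{3/4}e^{-2\pi y}$ for $y>0$, and $W_{u^0}(y)=0$ for $y<0$.

**Split real places.** The representation is a principal series with parameter $s=it_{\psi,v}/2$, so $|\mathrm{Re}\,s|\le1/8$. The vector $u^0$ has weight $-1/2$.

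In the non-compact model, a smooth vector $u$ is a symbol of order $-1-2\,\mathrm{Re}\,s$ on $\mathbb R$, and $W_u(y)=|y|^{1/2-s}\hat u(y)$. Therefore
$$|W_u(y)|\le\mathcal S(u)\,|y|^{1/4}(1+|y|)^{-2}.\tag{3.2}$$
Moreover, each function in $C_c^\infty(\mathbb R^\times)$ is $W_u$ for a unique smooth $u$, which depends on it continuously. For $\pm y>0$, $W_{u^0}(y)$ is a non-zero multiple of the classical Whittaker function $W_{\mp1/4,s}(4\pi|y|)$.

**Complex places.** The cover splits and $u^0$ is spherical. If $g$ sends the base point of $\mathbb H^3$ to $(x,h)\in\mathbb C\times\mathbb R_{>0}$, then
$$W_{gu^0}(y)=e_v(xy)\,|y|h\,K_\nu(4\pi|y|h),\qquad |\mathrm{Re}\,\nu|\le\tfrac14 .\tag{3.3}$$
The invariant norm is given by $\int|W_u(y)|^2\,dy/|y|_v$.

For $v\in\mathcal V$, the map $x\mapsto\mathbf n(x)u^0$ extends holomorphically from $\mathbb R$ to $|\mathrm{Im}\,x|<1$, with values in smooth vectors. Let $u^k$ be its value at $-ik$. Then
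$$W_{u^k}(y)=\exp(2\pi k\,\mathrm{tr}_{F_v/\mathbb R}\,y)\,W_{u^0}(y).\tag{3.4}$$

## 4. Weil representations and theta lifts

### 4.1. Theta lifts

We have an orthogonal decomposition $B=F\oplus B_0$, with $Q(x+z)=x^2+Q(z)$. Let $\omega$ denote the Weil representation for any of these three spaces, with $\omega(\mathbf n(x))\varphi=e(xQ)\varphi$. For Schwartz functions $\varphi,\varphi',\varphi''$ on $B(\mathbb A),\mathbb A,B_0(\mathbb A)$, put
$$\theta_B(g;x,y;\varphi)=\sum_{z\in B}\omega(g)\varphi(x^{-1}zy),\qquad\theta(g;\varphi')=\sum_{x\in F}\omega(g)\varphi'(x),$$
$$h(g;\varphi'',\psi)=\int_{[G]}\sum_{z\in B_0}\omega(g)\varphi''(x^{-1}zx)\,\psi(x)\,dx .$$
The last function is zero or belongs to a cuspidal representation with archimedean components $\tilde\sigma_v$ [W].

Let $c_{\psi,v}$ be the normalized matrix coefficient of $\psi$ at $v$. The Rallis inner product formula ([GQT]; see [N1, N2] for this case) reads
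$$\langle h(\varphi''_1,\psi),h(\varphi_2'',\psi')\rangle=\frac{\delta_{\psi,\psi'}}2\prod_v{}^{*}\int_{G_v}\langle\mathrm{Ad}(x)\varphi''_{1,v},\varphi''_{2,v}\rangle\,c_{\psi,v}(x)\,dx.\tag{4.1}$$
The factor $\frac12$ comes from replacing the Tamagawa measure of $[G]$ by the probability measure.

### 4.2. Change of polarization

For a Schwartz function $\Phi$ on $\mathbb A^2$, let $\hat\Phi$ be its symplectic Fourier transform, and put $E(g;\Phi)=\sum_{\xi\in F^2}\Phi(\xi g)$. Poisson summation gives $E(g;\Phi)=E(g;\hat\Phi)$. As in [N3], it also gives
$$\theta(g;\varphi_1')\overline{\theta(g;\varphi_2')}=E(g;\Phi),\qquad\Phi(c,d)=\int_{\mathbb A}\varphi_1'\Big(\frac{x+c}2\Big)\overline{\varphi_2'\Big(\frac{x-c}2\Big)}e(xd)\,dx.\tag{4.2}$$
Here $\Phi(0)=\langle\varphi_1',\varphi_2'\rangle$. Replacing $\varphi_2'(x)$ by $\varphi_2'(-x)$ replaces $\Phi(\xi)$ by $\hat\Phi(-\xi)$.

For genuine cusp forms $h,h'$ and any $\Phi$, define
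$$\mathcal E(\Phi;h,h')=\int_{[\mathrm{SL}_2]}\big(E(g;\Phi)-\Phi(0)-\hat\Phi(0)\big)\,h(g)\overline{h'(g)}\,dg.\tag{4.3}$$
This is unchanged when $\Phi$ is replaced by $\hat\Phi$.

## 5. Seesaw identity

### 5.1. Main results

**Schwartz functions.** Let $k=(k_v)_{v\in\mathcal V}\in[0,1)^r$, with $\kappa_v$ as in §2.3. Define $\varphi_k=\otimes_v\varphi_{k,v}$ on $B(\mathbb A)$ as follows.

- At a finite place, take the characteristic function of $\mathcal O_{\mathfrak p}$.
- At a ramified real place, take $e^{-2\pi Q(z)}$.
- At $v\in\mathcal V$, take $\exp\big(-\pi d_v\,\mathrm{tr}(z\,{}^t\bar z)+2\pi k_v\,\mathrm{tr}_{F_v/\mathbb R}Q(z)\big)$.

Each archimedean factor is a pure tensor for $B=F\oplus B_0$. For $v\in\mathcal V$, the function $\varphi_{k,v}$ is the value at $x=-ik_v$ of the holomorphic continuation of $\omega(\mathbf n(x))\varphi_{0,v}$.

Let $\mathfrak n$ be squarefree and prime to $S$. Define $\varphi_{k,\mathfrak n}$ by applying $q^{-1}(1+T_{\mathfrak p})$ to $\varphi_k$ for each $\mathfrak p\mid\mathfrak n$. By Eichler's commutation relation, the result is the same whether $T_{\mathfrak p}$ acts by left translation, by right translation, or through $\omega$.

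**The identity.** Put
$$\Theta(g;\varphi,\psi)=\int_X\theta_B(g;x,x;\varphi)\,\psi(x)\,dx .$$
For $\varphi=\varphi_{k,\mathfrak n}$ the integrand is even. So if $\varphi=\sum_\mu\varphi'_\mu\otimes\varphi''_\mu$, then
$$\Theta(g;\varphi,\psi)=\sum_\mu\theta(g;\varphi_\mu')\,h(g;\varphi''_\mu,\psi).\tag{5.1}$$
In particular, $\Theta$ is rapidly decreasing. We shall compute
$$I=\langle\Theta(\varphi_{k,\mathfrak n},\psi),\Theta(\varphi_k,\psi')\rangle$$
in two ways.

Let $c_{j,v}$ be the normalized matrix coefficient of the $K^1$-fixed vector of $\pi_j$ at $v$, and let $R$ denote right translation. Put
$$Z_v(\pi_j)=\int_{B^1_v}\langle R(u)\varphi_{k,v},\varphi_{k,v}\rangle\,c_{j,v}(u)\,du,\qquad Y_v=\int_{G_v}\langle\mathrm{Ad}(x)\varphi_{k,\mathfrak n,v},\varphi_{k,v}\rangle\,c_{\psi,v}(x)\,dx .$$
Let $\kappa_{\mathbb R}$ be the product of the $\kappa_v$ over the real places in $\mathcal V$.

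**Proposition 5.1.** *If all $\kappa_v\ge2$, then*
$$\sum_j\lambda_j(\mathfrak n^2)\mu_j(\psi)\overline{\mu_j(\psi')}\prod_v{}^*Z_v(\pi_j)=\delta_{\psi,\psi'}\prod_v{}^*Y_v+O\Big(\mathbf N\mathfrak n^A\,\kappa_{\mathbb R}^{-\delta}\prod_{v\in\mathcal V}\kappa_v^{d_v}\Big).$$

This is the combination of Lemmas 5.2, 5.3 and 5.4.

### 5.2. Jacquet–Langlands–Shimizu lifts

**Lemma 5.2.** *The cuspidal spectrum of $\mathrm{SL}_2$ contributes the left side of Proposition 5.1 to $I$.*

*Proof.* Put $f_j(g)=\iint_{X\times X}\theta_B(g;x,y;\varphi_k)\overline{\phi_j(x)}\phi_j(y)\,dx\,dy$. Unfolding shows that its constant term vanishes. Its Fourier coefficient at $n\in F^\times$ is $\prod_v\mathcal W_v(n,g_v)$, where
$$\mathcal W_v(y,g)=|y|_v\int_{B^1_v}\omega(g)\varphi_{k,v}(z_yu)\,c_{j,v}(z_yu)\,du,\qquad Q(z_y)=y.$$
We set $\mathcal W_v=0$ if no $z_y$ exists.

These are Whittaker functions of the Jacquet–Langlands transfer of $\pi_j$, evaluated at $\mathrm{diag}(y,1)g$ [JL, Sh]. Thus $f_j$ is the restriction of a cusp form on $\mathrm{GL}_2(\mathbb A)$. That form is not dihedral, so its norms on $[\mathrm{SL}_2]$ and $[\mathrm{PGL}_2]$ coincide. The Rankin–Selberg formula gives
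$$\|f_j\|^2=\prod_v{}^*\int_{F_v^\times}|\mathcal W_v(y,1)|^2\frac{dy}{|y|_v}=\prod_v{}^*Z_v(\pi_j).$$
For the last equality, use $dz=|y|_v\,dy\,du$ and the relation
$$\int_{B^1_v}\varphi_{k,v}(zu)c_{j,v}(u)\,du=|y|_v^{-1}\mathcal W_v(y,1)\overline{c_{j,v}(z)},\qquad y=Q(z).$$
The latter holds because the $K^1$-fixed vector is unique up to scalars.

The form $f_j$ has the same $T_{\mathfrak p}$-eigenvalues as $\phi_j$. By Lemma 3.1, the $f_j$ are mutually orthogonal.

For a cusp form $f$ on $\mathrm{SL}_2$, the function $\langle\theta_B(\cdot\,;x,y;\varphi_k),f\rangle$ is cuspidal on $X\times X$. By Eichler's relation and Lemma 3.1, it equals $\sum_j\langle f_j,f\rangle\phi_j(x)\overline{\phi_j(y)}$. Setting $x=y$ and integrating against $\psi$, we see that the cuspidal projection of $\Theta(\varphi_k,\psi)$ is $\sum_j\mu_j(\psi)f_j$. Passing to $\varphi_{k,\mathfrak n}$ multiplies $f_j$ by $\lambda_j(\mathfrak n^2)$. ∎

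### 5.3. The non-cuspidal spectrum

**Lemma 5.3.** *The rest of the spectrum contributes $O(\mathbf N\mathfrak n^A\prod_v\kappa_v^{d_v-\delta})$ to $I$.*

*Proof.* The constant term of $\Theta$ comes from the $z\in B$ with $Q(z)=0$, and $z=0$ contributes nothing. So $\Theta$ is cuspidal if $B$ is a division algebra.

Let $B=M_2(F)$. The projection of $\Theta(\varphi_k,\psi)$ to the constants is independent of $k$, and contributes $O(\mathbf N\mathfrak n^A)$.

The relevant Eisenstein series $E_\chi$ are indexed by the unitary Hecke characters $\chi$ that are unramified at all places. Write $\chi_v=|\cdot|^{2it_v}$ for $v\mid\infty$. The characters with $(t_v)$ in a unit box form a set of bounded measure.

First take $k=0$. A matrix of rank one is a scalar multiple of a column times a row. Summing over the scalar gives a Tate integral, and summing over the two lines gives two Eisenstein series. Thus the Mellin transform at $\chi$ of the constant term of $\Theta(\varphi_0,\psi)$ is a constant multiple of
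$$\Lambda(1,\chi)\int_X\psi\,E_\chi^2 ,$$
where $\Lambda$ denotes a completed $L$-function. This holds in the range of convergence, and then by continuation.

By Rankin–Selberg unfolding, the integral is a bounded multiple of $\Lambda(\frac12,\psi\otimes\chi)/\Lambda(1,\chi)^2$. Stirling's formula and (L3) give
$$|\langle\Theta(\varphi_0,\psi),E_\chi\rangle|^2\ll\frac{|L(\frac12,\psi\otimes\chi)|^2}{\mathfrak c(\chi)\,|L(1,\chi)|^2}\prod_vH_v(t_v,1)\ll\mathfrak c(\chi)^{-\delta}\prod_vH_v(t_v,1).$$

For general $k$, the $\chi$-component is obtained by continuing the spherical vector. This multiplies its squared norm by the ratios of the integrals $Z_v$ at $k_v$ and at $0$, because the local identity in Lemma 5.2 applies to every generic unitary spherical representation. By Lemma 6.3, the ratio at $v$ is $\kappa_v^{d_v-1}H_v(t_v,\kappa_v)/H_v(t_v,1)$.

The Hecke eigenvalues are $O(\mathbf N\mathfrak n)$. It remains to integrate over $\chi$ using Lemma 2.1. ∎

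### 5.4. Shintani lifts

**Lemma 5.4.** *$I$ equals the right side of Proposition 5.1.*

*Proof.* Decompose the characteristic function of $\hat{\mathcal O}$, once and for all, as a finite sum of pure tensors. Write $\varphi_{k,\mathfrak n}=\sum_ic_i\,\omega(g_i)\varphi_k$. This sum has $O(\mathbf N\mathfrak n^A)$ terms, with $|c_i|\le1$. The entries of $g_i\in\mathrm{SL}_2(\mathbb A_f)$ have denominators dividing a fixed multiple of $\mathbf N\mathfrak n$.

By (5.1) and (4.2), $I$ is the corresponding combination of expressions
$$(\Phi(0)+\hat\Phi(0))\langle h,h'\rangle+\mathcal E(\Phi;h,h').$$
By (4.1), the terms with $\Phi(0)$ add up to $\frac12\delta_{\psi,\psi'}\prod^*Y_v$. So do the terms with $\hat\Phi(0)$, since $\varphi_k$ is invariant under $x+z\mapsto-x+z$ for $x\in F$ and $z\in B_0$.

We now describe the data in the terms $\mathcal E$. Put $\Phi^{\mathbb R}(c,d)=e^{-\pi(c^2+d^2)}$. By (4.2), the function $\Phi_v/\Phi_v(0)$ equals:

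- $\Phi^{\mathbb R}$, at a ramified real place;
- $\Phi^{\mathbb R}(\xi\,\mathbf t(\tau_v)^{-1})$ with $\tau_v=(1-k_v)^{-1/2}\asymp\kappa_v$, at a split real place;
- $\Phi^{k_v}$, at a complex place, where for $\varepsilon=1/\kappa$
$$\Phi^k(c,d)=\exp\Big(-\frac{2\pi}{\varepsilon^2}\big(|d|^2+\varepsilon^2|c|^2+k\,\mathrm{Re}(d^2-\varepsilon^2c^2)\big)\Big).\tag{5.2}$$

These functions are their own Fourier transforms, and $\Phi_v(0)\asymp\kappa_v$ for $v\in\mathcal V$.

The finite part $\Phi_f$ is a matrix coefficient of the Heisenberg representation. Hence it is bounded, and supported in the dual of any lattice fixing both vectors. The same applies to $\hat\Phi_f$. So a fixed multiple of $\Phi_f$ is admissible in the sense of §8.1, with $m\ll\mathbf N\mathfrak n^A$.

At $v\in\mathcal V$, the components of $h$ and $h'$ are the vectors $u^{k_v}$. Normalizing them as in §8.1 takes out a further factor $\kappa_v$ at each complex place. Proposition 8.1 now gives the stated error. ∎

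## 6. Local integrals and the weighted variance

### 6.1. Local integrals

Put $\beta(\mathfrak n)=\prod_{\mathfrak p\mid\mathfrak n}\big(q^{-1/2}\lambda_\psi(\mathfrak p)+q^{-1}\big)$.

**Lemma 6.1.** *For $\mathfrak p\notin S$,*
$$\frac{Y_{\mathfrak p}}{Z_{\mathfrak p}(\pi_j)}=\frac{\zeta_{\mathfrak p}(2)L_{\mathfrak p}(\frac12,\psi)}{L_{\mathfrak p}(1,\mathrm{Ad}\,\pi_j)}\times\begin{cases}1&\mathfrak p\nmid\mathfrak n,\\ \beta(\mathfrak p)&\mathfrak p\mid\mathfrak n.\end{cases}$$

*Proof.* By §2.2, we may give $\mathcal O_{\mathfrak p}$, $\mathcal O^1_{\mathfrak p}$ and $K^*_{\mathfrak p}$ volume one.

Let $o$ be the vertex of the Bruhat–Tits tree corresponding to $\mathcal O_{\mathfrak p}$. Let $A_n$ be the sum, over the sphere of radius $n$, of the spherical function with normalized eigenvalue $\lambda$. Then
$$\sum_{n\ge0}A_nU^n=\frac{1-U^2}{1-q^{1/2}\lambda U+qU^2}.\tag{6.1}$$

Let $L_o,L_w,L_x$ be lattices representing vertices $o,w,x$, with $L_o$ and $L_w$ of equal volume. Choosing adapted bases in the source and in the target gives
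$$\mathrm{vol}\big(\mathrm{Hom}(L_w,L_o)\cap\mathrm{End}(L_x)\big)=q^{-\max(d(o,x),\,d(w,x))}.\tag{6.2}$$

The case $x=o$ shows that $Z_{\mathfrak p}$ is the even part of (6.1) at $U=q^{-1}$. This is $L_{\mathfrak p}(1,\mathrm{Ad}\,\pi_j)/\zeta_{\mathfrak p}(2)^2$. If $\mathfrak p\nmid\mathfrak n$, the case $w=o$ gives $Y_{\mathfrak p}=L_{\mathfrak p}(\frac12,\psi)/\zeta_{\mathfrak p}(2)$.

If $\mathfrak p\mid\mathfrak n$, we sum (6.2) over the $w$ at distance $0$ or $2$ from $o$. The sum is $(q+2)q^{-d(o,x)}$ for $x\ne o$, and $2+q^{-1}$ for $x=o$. Dividing by $q$, we get
$$Y_{\mathfrak p}=\Big(1+\frac2q\Big)\frac{L_{\mathfrak p}(\frac12,\psi)}{\zeta_{\mathfrak p}(2)}-\frac1{\zeta_{\mathfrak p}(2)}=\beta(\mathfrak p)\frac{L_{\mathfrak p}(\frac12,\psi)}{\zeta_{\mathfrak p}(2)}.\qquad∎$$

**Lemma 6.2.** *The ratio $Y_v/Z_v(\pi_j)$ is $2$ for $v\in S$, and $1$ for ramified real $v$.*

*Proof.* Both integrands equal $\|\varphi_{k,v}\|^2$, so the ratio is $\mathrm{vol}(G_v)/\mathrm{vol}(B^1_v)$. For $v\in S$, the image of $\mathcal O_v^\times$ has index two in $G_v$. Now apply §2.2. ∎

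For $v\in\mathcal V$, put
$$V_v(\kappa)=\int_{\mathbb R}\Xi_v(t_{\psi,v},\ell)\Big(\frac{\kappa^2\sinh^2\ell}{1+\kappa^2\sinh^2\ell}\Big)^{d_v/2}d\ell .$$
By dominated convergence, $\prod_vV_v(\kappa_v)\to V(\psi)$ when all $\kappa_v\to\infty$.

**Lemma 6.3.** *For $v\in\mathcal V$ there is $c_v>0$, independent of $j$ and $k$, such that*
$$Z_v(\pi_j)=c_v\,\kappa_v^{d_v-1}H_v(t_{j,v},\kappa_v),\qquad Y_v=c_v\,\pi^{-1}\kappa_v^{d_v}V_v(\kappa_v).$$

*Proof.* We drop the index $v$. Let $u=\mathbf t(e^{\ell/2})$, which moves the base point by distance $\ell$. The Gaussian integrals split into integrals over $(z_{11},z_{22})$ and over $(z_{12},z_{21})$. Computing the two determinants gives $\|\varphi_k\|^2=\kappa^{2d}\|\varphi_0\|^2$ and
$$\frac{\langle R(u)\varphi_k,\varphi_k\rangle}{\|\varphi_k\|^2}=\Big(\frac{\kappa^2}2(\cosh\ell-\cos\vartheta)\Big)^{-d},\qquad\frac{\langle\mathrm{Ad}(u)\varphi_k,\varphi_k\rangle}{\|\varphi_k\|^2}=(1+\kappa^2\sinh^2\ell)^{-d/2}.$$

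Up to a common constant, the radial measure is $2\pi d\,\sinh^d\!\ell\;d\ell$ on $B^1_v$ and twice this on $G_v$. Thus $Y=2\pi d\,\|\varphi_0\|^2\kappa^dV(\kappa)$.

For $Z$, we use the classical integrals
$$\int_1^\infty\frac{P_{-1/2+it}(x)}{x-\cos\vartheta}\,dx=\frac{\pi P_{-1/2+it}(-\cos\vartheta)}{\cosh\pi t},\qquad\int_0^\infty\frac{\cos t\ell\;d\ell}{\cosh\ell-\cos\vartheta}=\frac{\pi\sinh t(\pi-\vartheta)}{\sin\vartheta\,\sinh\pi t}.$$
The first applies when $d=1$. The second applies when $d=2$, after one integration by parts. Since $\sin\vartheta=2k/\kappa$, both cases give $Z=2\pi^2d\,\|\varphi_0\|^2\kappa^{d-1}H(t,\kappa)$. ∎

### 6.2. The weighted variance formula

Write $H(t_j,\kappa)=\prod_{v\in\mathcal V}H_v(t_{j,v},\kappa_v)$. Inserting Lemmas 6.1–6.3 into Proposition 5.1 gives the next statement.

**Proposition 6.4.** *If all $\kappa_v\ge2$, then*
$$\begin{aligned}\sum_jL^S(1,\mathrm{Ad}\,\pi_j)\,&\lambda_j(\mathfrak n^2)\,\mu_j(\psi)\overline{\mu_j(\psi')}\,\frac{H(t_j,\kappa)}{\prod_v\kappa_v}\\&=\delta_{\psi,\psi'}\frac{2^{|S|}}{\pi^r}\zeta_F^S(2)\,L^S(\tfrac12,\psi)\,\beta(\mathfrak n)\prod_vV_v(\kappa_v)+O\big(\mathbf N\mathfrak n^A\kappa_{\mathbb R}^{-\delta}\big).\end{aligned}$$

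## 7. Proof of main results

Put $c(\psi)=2^{|S|}\pi^{-r}C(\psi)L^S(\frac12,\psi)V(\psi)$. We first remove the weights.

**Lemma 7.1.** *As $T\to\infty$, uniformly for $T^{1/2}\le\kappa_v\le T^2$,*
$$\sum_j\mu_j(\psi)\overline{\mu_j(\psi')}\,H(t_j,\kappa)=\big(\delta_{\psi,\psi'}c(\psi)+o(1)\big)\prod_v\kappa_v .$$

*Proof.* Write $L^S(s,\mathrm{Ad}\,\pi_j)^{-1}=\sum_{\mathfrak a}b_j(\mathfrak a)\mathbf N\mathfrak a^{-s}$. By (3.1), each $b_j(\mathfrak a)$ is $0$ or $\pm\lambda_j(\mathfrak n^2)$, where the sign and the squarefree ideal $\mathfrak n\mid\mathfrak a$ depend only on $\mathfrak a$. For a small $\gamma>0$, put
$$P_j=L^S(1,\mathrm{Ad}\,\pi_j)\sum_{\mathfrak a}\frac{b_j(\mathfrak a)}{\mathbf N\mathfrak a}\,e^{-\mathbf N\mathfrak a/T^\gamma}.$$

Since $a\ge1$, we have $\kappa_{\mathbb R}\ge T^{1/2}$. Sum Proposition 6.4 over $\mathfrak a$. The errors total $O(T^{A\gamma-\delta/2})$. The main terms converge absolutely, and
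$$1-\beta(\mathfrak p)(q^{-1}-q^{-2})-q^{-3}=(1-q^{-2})\Big(1-\frac{\lambda_\psi(\mathfrak p)}{q^{1/2}(q+1)}\Big).$$
So the lemma holds with $P_j$ inserted in the sum. We remove $P_j$ in three ranges.

The terms with $\|t_j\|>T^3$ are negligible, with or without $P_j$, by Lemma 2.1.

The exceptional $j$ of (L2) contribute $O(T^{1/8+A\gamma+\epsilon})$, by (L1) and the bound $|\mu_j(\psi)|\le\|\psi\|_\infty$. This is $o(T^{1/2})$ when $\gamma$ is small.

For the other $j$, the Borel–Carathéodory and three circles theorems give $L^S(s,\mathrm{Ad}\,\pi_j)^{-1}\ll T^\epsilon$ for $\mathrm{Re}\,s\ge1-\sigma_0$ and $|\mathrm{Im}\,s|\le T/2$. Mellin inversion and a contour shift then give $P_j=1+O(T^{2\epsilon-\gamma\sigma_0})$.

The case $\psi=\psi'$ follows by positivity. The general case follows from it by the Cauchy–Schwarz inequality. ∎

**Theorem 7.2.** *Under Hypothesis (H), with $\psi,\psi',\Omega$ as in Theorem 1.1,*
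$$\lim_{T\to\infty}T^{-r}\sum_{|t_j|\in T\Omega}\mu_j(\psi)\overline{\mu_j(\psi')}=\delta_{\psi,\psi'}\,c(\psi)\,\mathrm{vol}(\Omega).$$

*Proof.* Let $\Psi$ be a linear combination of $\psi$ and $\psi'$. Lemma 7.1 gives $\sum_j|\mu_j(\Psi)|^2H(t_j,\kappa)=(c+o(1))\prod_v\kappa_v$ for an explicit constant $c$. By polarization, it suffices to show that the positive measures
$$\nu_T=T^{-r}\sum_j|\mu_j(\Psi)|^2\,\delta_{|t_j|/T}$$
converge vaguely on $[0,\infty)^r$ to $c\,dx$.

By the lower bound in Lemma 2.1,
$$\nu_T\Big(\prod_v[0,y_v]\Big)\ll\prod_vy_v\qquad(T^{-1/2}\le y_v\le T).\tag{7.1}$$
So vague limit points $\nu$ exist, and they satisfy (7.1) for all $y_v>0$. In particular, they give no mass to the coordinate hyperplanes.

Fix $y$ and take $\kappa=Ty$. We claim that the part of $T^{-r}\sum_j|\mu_j(\Psi)|^2H(t_j,\kappa)$ in which some $x_v=|t_{j,v}|/T$ lies outside $[1/N,N]$ is arbitrarily small, once $N$ and then $T$ are large.

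To see this, decompose each $x_v$ dyadically, and use (7.1) with the upper bound of Lemma 2.1. The range $x_v\le T^{-1/2}$ carries a factor $T^{-1/2}\log T$. The range $x_v>T$ is negligible by exponential decay. Hence
$$\int\prod_v\eta_v(x_v/y_v)\,d\nu(x)=c\prod_vy_v\qquad\text{for all }y.$$

The measure $c\,dx$ satisfies the same identity. In logarithmic coordinates, $(\nu-c\,dx)/\prod_vx_v$ is thus a tempered measure on $\mathbb R^r$ that annihilates all translates of $\prod_vx_v\eta_v(x_v)$. This is a Schwartz function whose Fourier transform has no zeros. Therefore $\nu=c\,dx$. ∎

**Corollary 7.3.** *Under Hypothesis (H), if $L(\frac12,\psi)\neq0$ and $\mathrm{vol}(\Omega)>0$, then $L(\frac12,\mathrm{Ad}\,\pi_j\times\psi)\ne0$ for $\gg T^r$ indices with $|t_j|\in T\Omega$.*

*Proof.* The $\mu_j(\psi)$ are bounded, so Theorem 7.2 shows that $\gg T^r$ of them are non-zero. By Ichino's formula [I2], $\mu_j(\psi)\ne0$ forces $L(\frac12,\psi)L(\frac12,\mathrm{Ad}\,\pi_j\times\psi)\neq0$. ∎

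## 8. Estimate of the error term

### 8.1. Setting

Fix Shintani lifts $h,h'$ of $\psi,\psi'$ whose archimedean components are the vectors $u^0$. Let $k_v\in[0,1)$ be arbitrary at the complex places. **Every estimate below is uniform in these $k_v$.**

Let $u=(u_v)$ be a family of smooth vectors indexed by the split real places. Define $h[u]$ by replacing $u^0$ with $u_v$ at those places, and with $\kappa_v^{-1/2}u^{k_v}$ at the complex places. Define $h'[u']$ likewise.

Let $\mathfrak d$ be the different and $L=\hat{\mathcal O}_F\times\hat{\mathfrak d}^{-1}$. The characteristic function $1_L$ is its own Fourier transform.

Let $m\ge1$ be an integer and $g_1\in\widetilde{\mathrm{SL}}_2(\mathbb A_f)$. We call $\Phi_f$ *admissible* if $\Phi_f$ and $\hat\Phi_f$ are bounded by $1$ and supported in $m^{-1}L\cap m^{-1}Lg_1^{-1}$.

For positive numbers $\tau=(\tau_v)$ indexed by the split real places, let $\Phi_\tau$ be the product of $\Phi_f$ and the normalized archimedean factors listed in §5.4.

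**Proposition 8.1.** *Let $\Phi_f$ be admissible. At the split real places take $\tau_v=(1-k_v)^{-1/2}$, and let $u_v,u_v'$ be the vectors $u^{k_v}$. Then*
$$\mathcal E\big(\Phi_\tau;R(g_1)h[u],h'[u']\big)\ll m^A\kappa_{\mathbb R}^{-\delta}.$$

**Outline of the proof.** We majorize $\mathcal E$ using
$$J(\Phi,h)=\int_{[\mathrm{SL}_2]}\sum_{\xi\ne0}|\Phi(\xi g)|\,|h(g)|^2\,dg .$$
Indeed, (4.3) gives
$$|\mathcal E(\Phi;h,h')|\le J(\Phi,h)^{1/2}J(\Phi,h')^{1/2}+|\hat\Phi(0)|\,\|h\|\,\|h'\|.\tag{8.1}$$

The integral $J$ unfolds to a sum of squares of Fourier coefficients against local kernels. At a complex place the kernel is concentrated in a sector of angle $1/\kappa_v$ (Lemma 8.2). Poisson summation then yields a sharp bound for sums over such sectors (Lemma 8.3). This bound turns a translation at a real place into a power saving (Lemma 8.4). A dyadic decomposition of $u^{k_v}$ finishes the argument.

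### 8.2. Local kernels

For $v\mid\infty$, a Schwartz function $\Phi_v$ and a smooth vector $u$, put
$$\mathcal K_v(y)=\int_{F_v^2}|\Phi_v(\xi)|\,|W_{g_\xi u}(y)|^2\,d\xi,$$
where $g_\xi$ is any element with bottom row $\xi$. Replacing $\Phi_v(\xi)$ by $\Phi_v(\xi/\rho)$ replaces $\mathcal K_v(y)$ by $|\rho|_v^2\,\mathcal K_v(y/\rho^2)$. At real places we always take $\rho>0$.

**Lemma 8.2.**

1. *If $v$ is real, then $\mathcal K_v(y)\le\mathcal S(\Phi_v)\mathcal S(u)^2|y|^{1/2}(1+|y|)^{-4}$. For $(\Phi^{\mathbb R},u^0)$, the kernel is continuous and positive on each half-line where $W_{u^0}\not\equiv0$.*

2. *Let $v$ be complex, $\varepsilon=1/\kappa$, $\Phi_v=\Phi^k$ and $u=\varepsilon^{1/2}u^k$. Then $\|u\|\ll1$. Writing $y=-|y|e^{i\alpha}$ with $|\alpha|\le\pi$, we have*
$$\mathcal K_v(y)\ll\varepsilon|y|\exp\Big(-\delta\sqrt{|y|(\varepsilon^2+\alpha^2)}\Big).$$
*Moreover, $\mathcal K_v(y)\gg\varepsilon^{-1}$ if $1\le\varepsilon^2|y|\le2$ and $|\alpha|\le\pi\varepsilon$.*

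*Proof.* For (1), take $g_\xi$ to be $\mathbf t(|\xi|^{-1})$ times a rotation, and apply (3.2).

For (2), we use that $|K_\nu(w)|\ll|w|^{-1/2}e^{-\mathrm{Re}\,w}$ for $\mathrm{Re}\,w>0$. The reverse inequality holds there when $|w|$ is large. With (3.4), the upper bound gives
$$\|u^k\|^2\ll\int_{-\pi}^\pi\frac{d\alpha}{\varepsilon^2+\alpha^2}\ll\varepsilon^{-1}.$$

Let $\xi=(c,d)$ with $c\ne0$, and let $c'$ be the upper left entry of $g_\xi$. For real $s$, the element $g_\xi\mathbf n(s)$ sends the base point to
$$\Big(\frac{c'}c-\frac{\bar cs+\bar d}{c\,P(s)},\ \frac1{P(s)}\Big),\qquad P(s)=|c|^2(s^2+1)+2s\,\mathrm{Re}(c\bar d)+|d|^2 .$$
Insert this in (3.3) and continue to $s=-ik$. Put
$$p=|d|^2+\varepsilon^2|c|^2,\qquad z=d^2-\varepsilon^2c^2,\qquad P=P(-ik).$$
Then $\mathrm{Re}\,P=p$ and $|P|^2=(p^2-k^2|z|^2)/\varepsilon^2$.

The continued character in (3.3) has modulus $\exp(4\pi k\,\mathrm{Re}(y\bar z)/|P|^2)$. This follows from the identity
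$$p\,\mathrm{Re}(y\bar c/c)-2\,\mathrm{Re}(c\bar d)\,\mathrm{Re}(y\bar d/c)=-\mathrm{Re}(y\bar z).$$
Consequently,
$$|W_{g_\xi u^k}(y)|^2\ll\frac{|y|}{|P|}\exp\Big(-8\pi\,\frac{|y|p-k\,\mathrm{Re}(y\bar z)}{|P|^2}\Big),\tag{8.2}$$
and the reverse inequality holds when $|y|/|P|$ is large.

Introduce coordinates $x\in[-1,1]$ and $\beta\in[-\pi,\pi]$ by
$$|d\pm\varepsilon c|^2=p(1\pm x),\qquad z=-p\sqrt{1-x^2}\,e^{i\beta}.$$
The measure $d\xi$ pushes forward to a constant multiple of $\varepsilon^{-2}p\,dp\,dx\,d\beta$.

Put $l=(\varepsilon^2+k^2x^2)^{1/2}$. Then $|P|=pl/\varepsilon$ and $1-k\sqrt{1-x^2}\cos\beta\asymp l^2+\beta^2$. Let $\beta'$ be the distance between $\alpha$ and $\beta$ modulo $2\pi$. The exponents in (5.2) and (8.2) are then comparable to $-U$ and $-U'$, where
$$U=\frac{p(l^2+\beta^2)}{\varepsilon^2},\qquad U'=\frac{|y|\varepsilon^2(l^2+\beta'^2)}{p\,l^2}.$$
Thus
$$\mathcal K_v(y)\ll|y|\iiint e^{-\delta(U+U')}\,\frac{dp\,d\beta\,dx}{l}.$$

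We have $UU'\ge|y|(l^2+\beta^2+\beta'^2)\ge\frac12|y|(\varepsilon^2+\alpha^2)$. Hence $U+U'\ge\frac12U+\sqrt{|y|(\varepsilon^2+\alpha^2)}$. The upper bound follows, because
$$\iiint e^{-\delta U/2}\,\frac{dp\,d\beta\,dx}l\ll\varepsilon^2\int_{-1}^1\frac{dx}{l^2}\ll\varepsilon .$$

For the lower bound, restrict to $|x|\le\varepsilon$, $|\beta|\le\varepsilon$ and $p_0\le p\le2p_0$, with $p_0$ a small constant. There $l\asymp\varepsilon$, the ratio $|y|/|P|$ is large, and $U,U'\ll1$. This region contributes $\gg\varepsilon|y|\asymp\varepsilon^{-1}$. ∎

### 8.3. Fourier coefficients in narrow sectors

Let $\Phi=1_L\otimes\bigotimes_{v\mid\infty}\Phi_v$, where $\Phi_v=\Phi^{k_v}$ at the complex places and $\Phi_v$ is any Schwartz function at the real places. For $\rho\in F_\infty^\times$, put $\Phi^{(\rho)}(\xi)=\Phi(\xi/\rho)$.

**Lemma 8.3.** *We have*
$$J(\Phi^{(\rho)},h[u])\ll\mathcal S(\Phi)\,\mathcal S(u)^2\,\big(\mathbf N\rho^{2}+\mathbf N\rho^{3/2}\big),$$
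*where $\mathcal S(\Phi)$ and $\mathcal S(u)$ are products of seminorms at the real places.*

*Proof.* **Step 1: unfolding.** Unfold the sum over $\xi\ne0$, apply Parseval's identity on the unipotent subgroup, and use uniqueness of Whittaker functionals. This gives
$$\mathbf N\rho^{-2}J(\Phi^{(\rho)},h[u])=\Sigma(\rho),\qquad\Sigma(\rho)=\sum_{D\in F^\times}w_D\prod_{v\mid\infty}\mathcal K_v(D/\rho_v^2).$$
The numbers $w_D\ge0$ come from the finite places. They depend on $h$, but not on $u$, $k$ or $\Phi_\infty$. We take $w_D=0$ if $D$ is negative at a ramified real place.

Let $y\in F_\infty^\times$, and let $\mathbf M=(M_v)$ be a family of numbers $\ge1$ indexed by the complex places. Put $M=\prod_vM_v$. Consider the box of all $D$ such that
$$1\le|D/y_v|\le2\quad(v\mid\infty),\qquad|\arg(-D/y_v)|\le\pi/M_v\quad(v\text{ complex}).$$
Let $\mathcal B(y,\mathbf M)$ be $M$ times the sum of $w_D$ over this box.

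Call the data *standard* if $\Phi_v=\Phi^{\mathbb R}$ and $u_v=u^0$ at all real places. Take standard data with $\kappa_v=M_v$. Let $\rho_v^2=y_v/M_v^2$ at complex places and $\rho_v^2=|y_v|$ at real places. The lower bounds of Lemma 8.2 give
$$\mathcal B(y,\mathbf M)\ll\Sigma(\rho),\qquad\mathbf N\rho^2=\mathbf Ny/M^4.\tag{8.3}$$

When $\mathbf M=\mathbf 1$, the form is $h$ itself. Siegel's mean value formula then gives $\Sigma(\rho)\le\|h\|_\infty^2$. Hence, for every $\mathbf M$,
$$\mathcal B(y,\mathbf M)\le M\,\mathcal B(y,\mathbf 1)\ll M.\tag{8.4}$$

Fix $M_0\ge1$. Let $C$ be the least constant such that
$$\mathcal B(y,\mathbf M)\le C\big(1+M\,\mathbf Ny^{-1/4}\big)\tag{8.5}$$
for all $y$ and all $\mathbf M$ with $M_v\le M_0$. It is finite by (8.4). We shall bound it independently of $M_0$.

**Step 2: covering by boxes.** We claim that if $\kappa_v\le M_0$ at all complex places, then
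$$\Sigma(\rho)\ll\mathcal S(\Phi)\mathcal S(u)^2\,C\,\big(1+\mathbf N\rho^{-1/2}\big).\tag{8.6}$$

Split the sum into dyadic ranges $|D/\rho_v^2|\asymp Y_v$. At a complex place, let $M_v$ be the point of $[1,\kappa_v]$ nearest to $Y_v^{1/2}$, and cover the circle by $O(M_v)$ evenly spaced arcs of length $2\pi/M_v$. By (8.5), the sum of $w_D$ over each resulting box is at most
$$\frac CM\big(1+\mathbf N\rho^{-1/2}\big)\prod_{v\text{ real}}\big(1+Y_v^{-1/4}\big)\prod_{v\text{ complex}}\big(1+M_vY_v^{-1/2}\big).$$

The remaining summation factors over the places. At a real place it is
$$\sum_YY^{1/2}(1+Y)^{-4}(1+Y^{-1/4})\ll1 .$$
At a complex place, Lemma 8.2 shows that the suprema of $\mathcal K_v$ over the arcs add up to $O(\varepsilon Ye^{-\delta\varepsilon\sqrt Y})$. So the factor there is
$$\ll\sum_{Y\le1}\varepsilon Y^{1/2}+\sum_{1<Y\le\varepsilon^{-2}}\varepsilon Y^{1/2}+\sum_{Y>\varepsilon^{-2}}\varepsilon^2Ye^{-\delta\varepsilon\sqrt Y}\ll1 .$$
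This proves (8.6).

**Step 3: the bound for $C$.** For standard data we have $\hat\Phi=\Phi$ and $\Phi(0)=1$. Thus $E(g;\Phi^{(\rho)})=\mathbf N\rho^2E(g;\Phi^{(1/\rho)})$. Integrating against $|h[u]|^2$ gives
$$\Sigma(\rho)\le\|h[u]\|^2+\mathbf N\rho^{-2}\,\Sigma(\rho^{-1}).$$
Here $\|h[u]\|\ll1$ by Lemma 8.2.

Let $N\ge1$. By (8.3) and (8.6), we obtain
$$\mathcal B(y,\mathbf M)\ll1+CN^{-3/2}\qquad\text{if }\ \mathbf Ny\ge N^2M^4.\tag{8.7}$$

If $N^2\le\mathbf Ny<N^2M^4$, we widen the sectors. Choose $1\le M_v'\le M_v$ with $\mathbf Ny=N^2M'^4$. Positivity of the $w_D$ and (8.7) give
$$\mathcal B(y,\mathbf M)\le\frac M{M'}\,\mathcal B(y,\mathbf M')\ll M\,\mathbf Ny^{-1/4}\big(N^{1/2}+CN^{-1}\big).$$

If $\mathbf Ny<N^2$, then (8.4) gives $\mathcal B(y,\mathbf M)\ll M\,\mathbf Ny^{-1/4}N^{1/2}$.

The three cases together show that $C\ll N^{1/2}+C/N$, with an implied constant independent of $N$ and $M_0$. Taking $N$ to be a large constant gives $C\ll1$. As $M_0$ was arbitrary, the lemma follows from (8.6). ∎

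### 8.4. Translation at the real places

**Lemma 8.4.** *For admissible $\Phi_f$, all $\tau_v>0$, and all smooth $u,u'$,*
$$\mathcal E\big(\Phi_\tau;R(g_1)h[u],h'[u']\big)\ll m^A\,\mathcal S(u)\,\mathcal S(u')\prod_v(\tau_v+\tau_v^{-1})^{-1/2}.$$

*Proof.* First replace the factors of $\Phi_\tau$ at the split real places by $\Psi_v(\xi/\rho_v)$, with $\Psi_v$ Schwartz. Put $\rho_v=1$ at the other places.

The substitution $\xi\mapsto\xi/m$ in the sum over $F^2$ turns $1_{m^{-1}L}$ into $1_L$, and $\rho$ into $m\rho$. So (8.1) and Lemma 8.3 bound $\mathcal E$ by $m^A\mathbf N\rho^{3/2}$ times seminorms, when $\mathbf N\rho\le1$.

When $\mathbf N\rho\ge1$, we first pass to the Fourier transform, which does not change $\mathcal E$. The bound is then $m^A\mathbf N\rho^2\cdot\mathbf N\rho^{-3/2}$ times seminorms. In both cases,
$$\mathcal E\ll m^A\,\mathcal S(\Psi)\,\mathcal S(u)\,\mathcal S(u')\,\mathbf N\rho.\tag{8.8}$$

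We return to $\Phi_\tau$. Applying a Weyl element where necessary, we may assume that all $\tau_v\ge1$.

Expand $u$ and $u'$ in weight vectors. The components decay faster than any power of the weight, in every seminorm. It therefore suffices to treat weight vectors, allowing a polynomial loss in the weights.

For weight vectors, the factor of $\Phi_\tau$ at $v$ may be replaced by its average
$$\Phi_{v,n}(\xi)=\frac1{2\pi}\int_0^{2\pi}\Phi^{\mathbb R}\big(\xi\,r_\alpha\,\mathbf t(\tau_v)^{-1}\big)e^{in\alpha}\,d\alpha .$$
Here $r_\alpha$ is rotation by $\alpha$, and $\pm n$ is the difference of the two weights. Its derivatives of order $i$ satisfy
$$|\partial^i\Phi_{v,n}(\xi)|\ll_i(1+|n|)^i\,\tau_v^{-1}\big(|\xi|+\tau_v^{-1}\big)^{-1-i}\big(1+|\xi|/\tau_v\big)^{-1}.$$

For $|\xi|\le\tau_v^{-1}$, this follows by differentiating under the integral. For larger $\xi$, use polar coordinates. The angular derivative multiplies by $\pm in$, and the operator $|\xi|\partial_{|\xi|}$ replaces $\Phi^{\mathbb R}$ by another Schwartz function. The integrand is concentrated on arcs of length $(\tau_v|\xi|)^{-1}$, and decays rapidly once $|\xi|>\tau_v$.

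A dyadic partition of unity now gives
$$\Phi_{v,n}(\xi)=\sum_{\rho_v=2^i/\tau_v,\ i\ge0}\frac{\Psi_{v,\rho_v}(\xi/\rho_v)}{\tau_v\rho_v\,(1+\rho_v/\tau_v)} .$$
Each seminorm of $\Psi_{v,\rho_v}$ is bounded by a polynomial in $n$, uniformly in $\rho_v$ and $\tau_v$. Apply (8.8) to each term. The sum over $\rho_v$ is $O(\tau_v^{-1}\log2\tau_v)$, which is enough. ∎

### 8.5. Proof of Proposition 8.1

Let $v$ be a split real place. By (3.4) and the asymptotic expansion of $W_{\mp1/4,s}$,
$$(y\partial_y)^nW_{u^k}(y)\ll_n|y|^{-1/4}\qquad(|y|\ge1),$$
uniformly in $k$. A smooth partition of unity into the ranges $|y|\ll1$ and $|y|\asymp4^i$ therefore gives
$$u^k=\sum_{i\ge0}2^{-i/2}\,\mathbf t(2^{-i})\,u_i .$$

The $u_i$ lie in a bounded set of smooth vectors that is independent of $k$. For $i\ge1$, this holds because the $W_{u_i}$ are bounded in $C_c^\infty(\mathbb R^\times)$. For $i=0$, it holds because $u_0=\int f(x)\,\mathbf n(x)u^0\,dx$, with $f$ in a bounded set of Schwartz functions. For each $k$, the series converges in the smooth topology.

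Expand $u$ and $u'$ in this way at every split real place. The quantity to be estimated becomes
$$\sum_{\mathbf i,\mathbf i'\in\mathbb Z_{\ge0}^a}2^{-(|\mathbf i|+|\mathbf i'|)/2}\,\mathcal E_{\mathbf i,\mathbf i'},$$
where $|\mathbf i|$ is the sum of the coordinates of $\mathbf i$. We bound $\mathcal E_{\mathbf i,\mathbf i'}$ in two ways.

First, each seminorm of $\mathbf t(2^{-i})u_i$ is $O(2^{Ai})$. So Lemma 8.4 gives
$$\mathcal E_{\mathbf i,\mathbf i'}\ll m^A\,2^{A(|\mathbf i|+|\mathbf i'|)}\,\kappa_{\mathbb R}^{-1/2}.\tag{8.9}$$

Second, we apply (8.1). In each of the two integrals $J$, translate $g$ so as to remove $g_1$ and the elements $\mathbf t(2^{-i_v})$ from the cusp form. This changes $\tau_v$ to $2^{-i_v}\tau_v$. Then majorize the finite part by $1_{m^{-1}L}$.

The resulting function $\Phi^+$ is non-negative. For any cusp form $h_1$ we therefore have
$$J(\Phi^+,h_1)=\mathcal E(\Phi^+;h_1,h_1)+\hat\Phi^+(0)\,\|h_1\|^2.$$
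The function $m^{-2[F:\mathbb Q]}1_{m^{-1}L}$ is admissible with $g_1=1$. So Lemma 8.4 bounds both integrals $J$ by $O(m^A)$, and
$$\mathcal E_{\mathbf i,\mathbf i'}\ll m^A.\tag{8.10}$$

Use (8.9) when $|\mathbf i|+|\mathbf i'|\le N$, and (8.10) otherwise. The total is
$$\ll m^A\big(2^{AN}\kappa_{\mathbb R}^{-1/2}+2^{-N/4}\big).$$
Choosing $2^N$ to be a small power of $\kappa_{\mathbb R}$ proves the proposition. ∎

## References

[BR] J. Bernstein and A. Reznikov, *Analytic continuation of representations and estimates of automorphic forms*, Ann. of Math. 150 (1999).

[GJ] S. Gelbart and H. Jacquet, *A relation between automorphic representations of GL(2) and GL(3)*, Ann. Sci. Éc. Norm. Supér. 11 (1978).

[GQT] W. T. Gan, Y. Qiu and S. Takeda, *The regularized Siegel–Weil formula (the second term identity) and the Rallis inner product formula*, Invent. Math. 198 (2014).

[HB] D. R. Heath-Brown, *A mean value estimate for real character sums*, Acta Arith. 72 (1995).

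[HT] P. Humphries and J. Thorner, *Zeros of Rankin–Selberg L-functions in families*, Compos. Math. 160 (2024); arXiv:2103.05634.

[I1] A. Ichino, *Pullbacks of Saito–Kurokawa lifts*, Invent. Math. 162 (2005).

[I2] A. Ichino, *Trilinear forms and the central values of triple product L-functions*, Duke Math. J. 145 (2008).

[JL] H. Jacquet and R. P. Langlands, *Automorphic forms on GL(2)*, Lecture Notes in Math. 114, 1970.

[Li] X. Li, *Upper bounds on L-functions at the edge of the critical strip*, Int. Math. Res. Not. (2010).

[LL] J.-P. Labesse and R. P. Langlands, *L-indistinguishability for SL(2)*, Canad. J. Math. 31 (1979).

[LS] W. Luo and P. Sarnak, *Quantum variance for Hecke eigenforms*, Ann. Sci. Éc. Norm. Supér. 37 (2004).

[MV] P. Michel and A. Venkatesh, *The subconvexity problem for GL₂*, Publ. Math. IHÉS 111 (2010).

[N1] P. D. Nelson, *Quantum variance on quaternion algebras, I and II*, arXiv:1601.02526 and arXiv:1702.02669.

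[N2] P. D. Nelson, *Quantum variance on quaternion algebras, III*, arXiv:1903.08686.

[N3] P. D. Nelson, *The spectral decomposition of |θ|²*, arXiv:1601.02529.

[Q] Y. Qiu, *Periods of Saito–Kurokawa representations*, Int. Math. Res. Not. (2014).

[R] D. Ramakrishnan, *Modularity of the Rankin–Selberg L-series, and multiplicity one for SL(2)*, Ann. of Math. 152 (2000).

[Sa] P. Sarnak, *Integrals of products of eigenfunctions*, Int. Math. Res. Not. (1994).

[Sh] H. Shimizu, *Theta series and automorphic forms on GL₂*, J. Math. Soc. Japan 24 (1972).

[SS] Z. Shem-Tov and L. Silberman, *Arithmetic quantum unique ergodicity for products of hyperbolic 2- and 3-spaces*, arXiv:2206.05955.

[SZ] P. Sarnak and P. Zhao, *The quantum variance of the modular surface*, with an appendix by M. Woodbury, Ann. Sci. Éc. Norm. Supér. 52 (2019).

[W] J.-L. Waldspurger, *Correspondance de Shimura*, J. Math. Pures Appl. 59 (1980); *Correspondances de Shimura et quaternions*, Forum Math. 3 (1991).

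[Z] P. Zhao, *Quantum variance of Maass–Hecke cusp forms*, Comm. Math. Phys. 297 (2010).
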